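\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{alphThm}{Theorem}
\renewcommand{\thealphThm}{\Alph{alphThm}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\uSp}{\underline{\mathrm{Sp}}}
\newcommand{\An}{\mathrm{An}}
\newcommand{\Fin}{\mathrm{Fin}}
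\newcommand{\Et}{\mathrm{Et}}
\newcommand{\Mult}{\mathrm{Mult}}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\Lex}{\mathrm{Lex}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Orb}{\mathrm{Orb}}
\newcommand{\Norm}{\mathrm{Norm}}
\newcommand{\dbl}{\mathrm{dbl}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\introheader}[1]{\medskip\noindent\textbf{#1}}

\title{Multiplicative functors on equivariant spectra and the rigidity of norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the symmetric monoidal functors between categories of compact genuine equivariant spectra for finite groups, without assuming that they preserve any limit or colimit. When the target group has prime power order, they correspond to finite bisets and are built from geometric fixed points, restrictions and Hill--Hopkins--Ravenel norms. In general they correspond to twisted bisets, and new examples appear. The main technical result is a unique factorisation theorem: every symmetric monoidal functor from a stable category to spectra is uniquely a finite tensor product of exact ones. We then consider a compact Lie group $G$ and all finitary systems of finite-index norms on $G$-spectra, distributive or not. We show that there is a unique one extending the smash product if and only if $G$ is solvable.
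\end{abstract}

\tableofcontents

\section{Introduction}

Three constructions on genuine equivariant spectra respect the smash product: restriction along a homomorphism, geometric fixed points, and the norm \cite{GM97,HHR16}. The first two preserve colimits. The norm is not even additive, and its effect on colimits is governed instead by a distributive law.

Every uniqueness theorem for norms that we know of takes this law as a hypothesis. This is so for finite groups \cite{Nar17,CHLL24}, and for the theorem of Hilman, Juran and Stewart \cite{HJS26} that $G$-spectra carry a unique distributive system of finite-index norms for every compact Lie group $G$. The hypothesis is what allows one to apply a universal property. Two basic questions are left open by this approach. Are there further multiplicative operations on equivariant spectra? And is distributivity an axiom, or is it forced by the smash product?

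Algebra gives no reason to expect rigid answers. Replacing a perfect complex over $\Q$ by its homology is a symmetric monoidal endofunctor which is additive but not exact. We will see that the sphere spectrum behaves differently. Our aims are to
\begin{enumerate}[label=(\alph*)]
\item determine the structure of arbitrary symmetric monoidal functors into spectra,
\item classify those between categories of equivariant spectra for finite groups, and
\item decide for which compact Lie groups distributivity is automatic.
\end{enumerate}

We say ``category'' for $\infty$-category, and \emph{multiplicative functor} for a symmetric monoidal functor on which no further condition is imposed. Let $\Sp^{H,\omega}$ be the category of compact genuine $H$-spectra.

\begin{mainthm}
For finite groups $G$ and $H$, the anima of multiplicative functors $\Sp^{H,\omega}\to\Sp^G$ is the groupoid of twisted $(G,H)$-bisets. If $G$ has prime power order, this is the groupoid of finite $(G\times H)$-sets, and every multiplicative functor is a finite tensor product of functors
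\[
N_L^G\circ\alpha^*\circ\Phi^K,\qquad K\leq H,\quad L\leq G,\quad \alpha\colon L\to W_HK.
\]
For a compact Lie group $G$, the anima of finitary systems of finite-index norms extending the smash product of $G$-spectra is contractible if and only if $G$ is solvable.
\end{mainthm}

Here \emph{finitary} means that the norms preserve filtered colimits, so that they are determined on compact objects. We now describe the ingredients.

\introheader{Unique factorisation.}
Let $\C$ be a small stable symmetric monoidal category. The multiplicative functors $\C\to\Sp$ form an $\mathbb{E}_\infty$-monoid $\Mult(\C,\Sp)$ under the pointwise tensor product.

\begin{alphThm}[Theorem~\ref{thm:factor}]\label{thmA}
The $\mathbb{E}_\infty$-monoid $\Mult(\C,\Sp)$ is free on the anima of exact multiplicative functors.
\end{alphThm}

For instance, the only multiplicative endofunctors of finite spectra are the tensor powers $X\mapsto X^{\otimes d}$, and the automorphism group of the $d$-th one is $\Sigma_d$. It also follows that every multiplicative functor $\C\to\Sp^G$ is polynomial, for any compact Lie group $G$.

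The proof has two steps. A multiplicative functor $F$ sends the separable algebra $\unit\times\unit$ to a finite separable algebra over $\bS$, and the points of the latter turn out to be the factorisations of $F$ into two factors. This reduces us to additive functors. The failure of an additive functor to be exact is measured by a $\Z$-module spectrum. In our situation that spectrum is finite, and so it vanishes.

\introheader{Classification.}
Let $\D$ be a presentably symmetric monoidal stable category, and let $\Et(\D)$ be the opposite of the category of dualisable separable commutative algebras in $\D$. It is an ordinary category. We say that $\D$ \emph{has enough points} if its unit is compact and the colimit-preserving multiplicative functors $\D\to\Sp$ are jointly conservative. This holds for $\Sp^G$ for every compact Lie group $G$.

\begin{alphThm}[Theorem~\ref{thm:class}]\label{thmB}
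If $H$ is finite and $\D$ has enough points, then $\Mult(\Sp^{H,\omega},\D)$ is equivalent to the groupoid of finite-limit-preserving functors $\Fin_H\to\Et(\D)$.
\end{alphThm}

For $\D=\Sp^G$ with $G$ finite, such a functor amounts to a \emph{twisted biset}: a finite $H$-set for each subgroup of $G$, with gluing data at each prime (Definition~\ref{def:biset}). This gives the first half of the Main Theorem. One consequence is that, for groups of prime power order, the $(2,1)$-category of bisets is a \emph{full} subcategory of the category of symmetric monoidal categories. For $G=C_6$, on the other hand, there is a twisted form of the tensor square which comes from no biset (Example~\ref{ex:c6}).

\introheader{Normed structures.}
Let $G$ be a compact Lie group and $\N$ a system of finite-index transfers. Write $\Norm_\N(G)$ for the anima of finitary $\N$-normed structures on $G$-spectra which extend the smash product.

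\begin{alphThm}[Theorem~\ref{thm:norms}]\label{thmC}
A point of $\Norm_\N(G)$ is distributive if and only if its norms have the usual geometric fixed points on objects. If $G$ is solvable, this is automatic and $\Norm_\N(G)$ is contractible. If $G$ is not solvable and $\N$ contains all finite-index inclusions, then non-distributive normed structures exist.
\end{alphThm}

For a source group $H$ of positive dimension, Theorem~\ref{thmA} reduces the classification of multiplicative functors $\Sp^{H,\omega}\to\Sp$ to that of the exact ones. We do not classify the latter, and Theorem~\ref{thmC} does not need this.

\subsection*{Relation to other work}
The existence and uniqueness of the \emph{distributive} normed structure is due to \cite{HJS26} and is an input to Theorem~\ref{thmC}. Our check of distributivity in Proposition~\ref{prop:dist} follows their argument for cartesian structures. Building norms by sifted extension from finite pointed sets is the method of Bachmann--Hoyois \cite{BH21}, whose universal property we use in Theorem~\ref{thmB}.

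Theorem~\ref{thmA} is a categorical relative of the theory of multiplicative polynomial laws and norm functors in algebra \cite{Rob80,Fer98}. Excisive functors on spectra have been analysed in \cite{Gla16,ABHS25}. In those theories polynomiality is assumed, whereas here it is a conclusion. The $\Z$-module in Proposition~\ref{prop:exact} comes from the cofibre of $\tau$ in Pstr\k{a}gowski's synthetic spectra \cite{Pst23}.

We use separable algebras as developed by Balmer \cite{Bal14} and Ramzi \cite{Ram23}. Naumann, Pol and Ramzi \cite{NPR24,NPR26} showed that for $p$-groups all separable algebras in compact $G$-spectra come from $G$-sets, that this fails in general, and that the Galois theory is that of the Burnside ring. We include proofs of the forms of these statements that we need. They also found a solvability dichotomy for normed separable algebras. That dichotomy and ours both go back to the idempotents of Dress \cite{Dre69}.

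\subsection*{Organisation of the paper}
Section~\ref{sec:prelim} fixes conventions and collects facts on separable algebras. Theorem~\ref{thmA} is proved in Section~\ref{sec:factor}. In Section~\ref{sec:class} we prove Theorem~\ref{thmB} and make it explicit for finite groups. Section~\ref{sec:norms} treats normed structures and proves Theorem~\ref{thmC}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Recollections and conventions}
\begin{itemize}
\item $\C$ always denotes a small stable category with a symmetric monoidal structure that is exact in each variable. $\D$ always denotes a presentably symmetric monoidal stable category, with dualisable objects $\D^\dbl$ and duality $\mathbb{D}$. For $A\in\D$ we write $\pi_0A=[\unit,A]$.
\item $\Mult(-,-)$ is the anima of multiplicative functors. A \emph{point} of $\D$ is a colimit-preserving multiplicative functor $\D\to\Sp$.
\item For a finite group $H$, $\Fin_H$ is the category of finite $H$-sets, and $\Fin_{H,+}$ is that of finite pointed $H$-sets with the smash product. We regard the maps $T_+\to T'_+$ as partial maps from $T$ to $T'$. $\Lex(-,-)$ is the groupoid of finite-limit-preserving functors.
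\item Subgroups of compact Lie groups are closed. The geometric fixed point functors $\Phi^K\colon\Sp^G\to\Sp$ are jointly conservative points, and $\Phi^G$ is the localisation which kills the proper orbits. We also write $\Phi^K$ for the refinement with values in $\Sp^{W_GK}$.
\end{itemize}

For a finite spectrum $Z$, let $b_p(Z)$ be the total dimension of $H_*(Z;\F_p)$. If $Y$ is a compact $C_p$-spectrum, then tensoring with $Y$ commutes with Borel completion, so $(\F_p\otimes Y)^{tC_p}\simeq\F_p^{tC_p}\otimes\Phi^{C_p}Y$. This gives the localisation formula of Smith theory,
\begin{equation}\label{eq:smith}
b_p(\Phi^{C_p}Y)=\dim_{\F_p}\pi_0(\F_p\otimes Y)^{tC_p}.
\end{equation}
The right-hand side depends only on the underlying spectrum of $Y$ with its $C_p$-action.

\subsection{\'Etale algebras}
We phrase separability so that it makes no reference to addition.

\begin{definition}
A map $q\colon A\to B$ of commutative algebras in a symmetric monoidal category is \emph{clopen}, with idempotent $e\colon\unit\to A$, if there is a map $s\colon B\to A$ in the homotopy category such that $qs=\id$ and $sq$ is multiplication by $e$. A commutative algebra $A$ is \emph{\'etale} if it is dualisable and the multiplication $A\otimes A\to A$ is clopen.
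\end{definition}

Every multiplicative functor preserves clopen maps, their idempotents, and \'etale algebras. If $q$ is a clopen map in $\D$, then $e=sq(1)$ is idempotent and $q(e)=1$. Both $A[e^{-1}]$ and $B$ split the endomorphism $sq$, so $q$ induces an equivalence $A[e^{-1}]\simeq B$. Conversely, localisations at idempotents are clopen. The \'etale algebras in $\D$ are therefore the dualisable separable commutative algebras.

Let $\Et(\D)$ be the opposite of the full subcategory of $\CAlg(\D)$ on the \'etale algebras. We write $X=\Spec A$ and $A=\cO(X)$ for corresponding objects. A \emph{summand} of $X$ is an object $\Spec A[e^{-1}]$ with $e\in\pi_0A$ idempotent.

The diagonal $\Map(A,B)\to\Map(A\otimes A,B)$ is a monomorphism when $A$ is \'etale, so $\Et(\D)$ is an ordinary category. \'Etale algebras are closed under tensor products, finite products and localisation at idempotents. An equaliser in $\Et(\D)$ is a pullback of a diagonal, hence a summand. Thus $\Et(\D)$ has finite limits and finite coproducts, and points of $\D$ preserve them.

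\begin{lemma}\label{lem:etsp}
The functor $T\mapsto\Spec\bS^T$ is an equivalence $\Fin\simeq\Et(\Sp)$.
\end{lemma}
\begin{proof}
Let $A$ be \'etale, let $k$ be a field, and put $B=H_*(A;k)$. This is a finite-dimensional graded-commutative separable algebra. Every graded $B$-module $M$ is a retract of $B\otimes_kM$, so every graded ideal is a direct summand. The elements of non-zero degree generate a nilpotent ideal, which must therefore vanish.

As this holds for all $k$, the integral homology of $A$ is a finite free separable $\Z$-algebra in degree $0$. By Minkowski's theorem it is $\Z^T$ for a finite set $T$. By the Hurewicz theorem $\pi_0A=\Z^T$. Its idempotents split $A$ as a product of algebras whose unit maps are homology isomorphisms, so $A\simeq\bS^T$. Finally, algebra maps $\bS^T\to\bS$ correspond to elements of $T$.
\end{proof}

A point $\varphi$ of $\D$ thus sends each $X\in\Et(\D)$ to a finite set $\varphi X$.

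\begin{lemma}\label{lem:bounded}
If $\D$ has enough points and $X\in\Et(\D)$, then the cardinality of $\varphi X$ is bounded independently of the point $\varphi$.
\end{lemma}
\begin{proof}
We use the splitting tower of \cite{Bal14}. Let $X_n\subset X^n$ be the summand complementary to all the diagonals. Then $\varphi X_n$ is the set of injective $n$-tuples in $\varphi X$. Every point therefore kills $\operatorname{colim}_n\cO(X_n)$, so this algebra is zero. Since the unit is compact, some $\cO(X_n)$ is zero.
\end{proof}

\subsection{Left exact functors}
Let $H$ be a finite group.

\begin{lemma}\label{lem:corep}
Every finite-limit-preserving functor $f\colon\Fin_H\to\Fin$ has the form $\Map_H(S,-)$ for a finite $H$-set $S$.
\end{lemma}
\begin{proof}
The functor is corepresented by a pro-object, that is, by a profinite $H$-set $S$. Its value on the trivial $H$-set with two elements is the set of open and closed subsets of $S/H$. This set is finite, so $S$ is finite.
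\end{proof}

For $T\in\Fin_H$, the diagonal makes $T_+$ a commutative algebra in $\Fin_{H,+}^\op$. A multiplicative functor $F\colon\Fin_{H,+}\to\D^\dbl$ therefore gives commutative algebras $\mathbb{D}F(T_+)$, contravariantly in $T$.

\begin{lemma}\label{lem:lex}
These algebras are \'etale, and $rF\colon T\mapsto\Spec\mathbb{D}F(T_+)$ is a finite-limit-preserving functor $\Fin_H\to\Et(\D)$.
\end{lemma}
\begin{proof}
An inclusion $U\subset T$ gives a clopen map in $\Fin_{H,+}^\op$. The section is the collapse map $T_+\to U_+$, and the idempotent is the characteristic map $\chi_U\colon T_+\to S^0$. Applying this to the diagonal of $T$ shows that $\mathbb{D}F(T_+)$ is \'etale.

The functor $rF$ preserves finite products because $F$ is multiplicative. If $U$ is the equaliser of $u,v\colon T\to T'$, then $\chi_U=\chi_\Delta\circ(u,v)$. So $rF(U)$ is the summand of $rF(T)$ cut out by the pullback of the idempotent of the diagonal of $rF(T')$. This is the equaliser of $rF(u)$ and $rF(v)$.
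\end{proof}

\section{Factorisation of multiplicative functors}\label{sec:factor}

\subsection{The degree}
Let $F\colon\C\to\Sp$ be multiplicative. Apply Lemma~\ref{lem:lex} to the composite $\Fin_+\to\Sp^\omega\to\C\to\Sp$. By Lemmas~\ref{lem:etsp} and~\ref{lem:corep}, there is a finite set $S_F$ with
\[
\Map_{\CAlg(\Sp)}\big(F(\unit^T),\bS\big)\cong\Map(S_F,T),
\]
naturally in the finite set $T$. We call the cardinality of $S_F$ the \emph{degree} of $F$. By the Yoneda lemma, $S_{F\otimes F'}\cong S_F\sqcup S_{F'}$. A factorisation $F\simeq\bigotimes_{t\in T}F_t$ thus determines a map $S_F\cong\coprod_tS_{F_t}\to T$.

\begin{proposition}\label{prop:fibre}
For a finite set $T$, this construction identifies the fibre of
\[
\textstyle\bigotimes\colon\Mult(\C,\Sp)^T\longrightarrow\Mult(\C,\Sp)
\]
over $F$ with the set $\Map(S_F,T)$.
\end{proposition}
\begin{proof}
The product $\C^T$ is also the coproduct of $T$ copies of $\C$ among symmetric monoidal categories. Under the resulting equivalence $\Mult(\C^T,\Sp)\simeq\Mult(\C,\Sp)^T$, our map is restriction along the diagonal $\Delta\colon\C\to\C^T$.

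Pass to presheaves of anim\ae{} with the Day convolution. Multiplicative functors out of $\C$ then become colimit-preserving multiplicative functors out of $\mathcal{P}(\C)$. Consider the adjunction
\[
\Delta_!\colon\mathcal{P}(\C)\rightleftarrows\mathcal{P}(\C^T):\Delta^*.
\]
The right adjoint preserves colimits and sends the representable $(Y_t)$ to the representable $\bigoplus_tY_t$. The projection formula holds, because it holds on representables. The right adjoint is conservative, because $(Y_t)$ is a retract of $\Delta(\bigoplus_tY_t)$. By the Barr--Beck--Luri{e} theorem, as in \cite[Prop.~5.29]{MNN17}, $\mathcal{P}(\C^T)$ is the symmetric monoidal category of modules over $\unit^T$ in $\mathcal{P}(\C)$.

By the universal property of module categories \cite[Cor.~4.8.5.21]{HA}, extensions of $F$ along $\Delta$ correspond to algebra maps $F(\unit^T)\to\bS$. An extension is sent to its value on the counit $\Delta(\unit^T)\to\unit$, whose $t$-th coordinate is the projection $\mathrm{pr}_t$. The factorisation $(F_t)$ is therefore sent to $\bigotimes_tF_t(\mathrm{pr}_t)$. This is the map $\coprod_tS_{F_t}\to T$ with value $t$ on $S_{F_t}$.
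\end{proof}

\subsection{Functors of degree one}

\begin{proposition}\label{prop:exact}
A multiplicative functor $F\colon\C\to\Sp$ is exact if and only if it has degree one.
\end{proposition}
\begin{proof}
Exact functors clearly have degree one. Suppose that $F$ has degree one. Then $F(0)=0$, and the two projections identify $F(\unit\oplus\unit)$ with $\bS\times\bS$. If $e_1,e_2\colon\unit\to\unit\oplus\unit$ are the inclusions, it follows that $F(e_1)=(1,0)$ and $F(e_2)=(0,1)$.

For $X_1,X_2\in\C$, the spectrum $F(X_1\oplus X_2)$ is a module over $F(\unit\oplus\unit)$. On it, $F(e_i)$ acts as $F$ applied to the projector onto $X_i$. These two orthogonal projectors therefore add up to the identity, and $F$ is additive.

By \cite[Prop.~1.4.2.13]{HA}, it remains to show that the assembly maps $\tau_X\colon\Sigma F(\Omega X)\to F(X)$ are equivalences. Since $F$ is multiplicative, $\tau_X\simeq\tau_\unit\otimes F(X)$. We must thus show that the cofibre $Z$ of $\tau_\unit$ vanishes. It is a finite spectrum, because $F(\Omega\unit)$ is invertible.

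Let $\mathcal{Q}$ be the category of additive functors $\C^\op\to\Sp$, and let $\nu\colon\C\to\mathcal{Q}$ send $X$ to the connective cover of the mapping spectrum $\mathrm{map}(-,X)$. The category $\mathcal{Q}$ is the stabilisation of $\mathcal{P}_\Sigma(\C)$, so $\nu$ is the universal additive functor to a presentable stable category. Hence $F\simeq\widehat F\nu$ for a colimit-preserving functor $\widehat F\colon\mathcal{Q}\to\Sp$. The assembly map $\Sigma\nu(\Omega\unit)\to\nu(\unit)$ is
\[
\tau_{\geq1}\mathrm{map}(-,\unit)\longrightarrow\tau_{\geq0}\mathrm{map}(-,\unit).
\]
Its cofibre is a presheaf of abelian groups, and so is a module over $\Z$ in $\mathcal{Q}$. Colimit-preserving functors preserve such modules, so $Z$ is a $\Z$-module.

If $Z$ were non-zero, it would have a retract of the form $\Sigma^n\Z$ or $\Sigma^n\Z/p^k$, as its homotopy groups are finitely generated. These Eilenberg--Mac Lane spectra have infinite-dimensional mod $p$ homology. They are therefore not finite, and $Z=0$.
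\end{proof}

\subsection{Unique factorisation}
Let $\Ex(\C,\Sp)\subset\Mult(\C,\Sp)$ be the components of the exact functors.

\begin{theorem}\label{thm:factor}
The tensor product induces an equivalence
\[
\coprod_{d\geq0}\big(\Ex(\C,\Sp)^d\big)_{h\Sigma_d}\xrightarrow{\ \sim\ }\Mult(\C,\Sp).
\]
\end{theorem}
\begin{proof}
By Propositions~\ref{prop:fibre} and~\ref{prop:exact}, the fibre of $\Ex(\C,\Sp)^d\to\Mult(\C,\Sp)$ over $F$ is the set of bijections $S_F\to\{1,\dots,d\}$, with its evident $\Sigma_d$-action. This set is free and transitive if $d$ is the degree of $F$, and empty otherwise. Every fibre of the displayed map is thus contractible.
\end{proof}

\begin{corollary}\label{cor:poly}
Suppose that $\D$ has enough points and let $F\colon\C\to\D$ be multiplicative. Then $F$ is $d$-excisive for some $d$, and its filtered-colimit-preserving extension $\mathrm{Ind}(\C)\to\D$ preserves sifted colimits.
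\end{corollary}
\begin{proof}
Both assertions can be checked after applying the points $\varphi$ of $\D$, provided $d$ can be chosen independently of $\varphi$. Each $\varphi F$ is a tensor product of $d_\varphi$ exact functors, and is therefore $d_\varphi$-excisive. Its extension is a finite tensor product of colimit-preserving functors, and so preserves sifted colimits. Finally, $2^{d_\varphi}$ is the cardinality of $\varphi\Spec F(\unit\times\unit)$, which is bounded by Lemma~\ref{lem:bounded}.
\end{proof}

\section{The classification}\label{sec:class}

\subsection{Functors out of $H$-spectra}
Fix a finite group $H$. We first classify multiplicative functors out of finite pointed $H$-sets.

\begin{proposition}\label{prop:pointed}
The construction of Lemma~\ref{lem:lex} is an equivalence
\[
r\colon\Mult(\Fin_{H,+},\D^\dbl)\xrightarrow{\ \sim\ }\Lex(\Fin_H,\Et(\D)).
\]
\end{proposition}
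\begin{proof}
Let $\E$ be the opposite of the category of \'etale algebras and \emph{non-unital} commutative algebra maps. It is symmetric monoidal, and $X\mapsto\mathbb{D}\cO(X)$ is a multiplicative functor $V\colon\E\to\D^\dbl$. The unitalisation of a unital algebra $A$ is $\unit\times A$. The anima of non-unital maps $A\to B$ is therefore
\[
\Map_{\CAlg(\D)}(\unit\times A,B)\simeq\coprod_{e\in\pi_0B\text{ idempotent}}\Map_{\CAlg(\D)}(A,B[e^{-1}]).
\]
So $\E$ is an ordinary category. It is the category of partial maps in $\Et(\D)$ which are defined on a summand.

Let $f\in\Lex(\Fin_H,\Et(\D))$. Every inclusion $U\subset T$ is the equaliser of two maps to a trivial $H$-set with two elements, so $f(U)$ is a summand of $f(T)$. As $f$ preserves products and pullbacks, it extends to a multiplicative functor on partial maps, $f_+\colon\Fin_{H,+}\to\E$. We put $c(f)=Vf_+$ and show that $c$ is inverse to $r$.

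The category $\Fin_H^\op$ is cocartesian monoidal, so a multiplicative functor from it to $\D$ lifts uniquely to $\CAlg(\D)$ \cite[Prop.~3.2.4.9]{HA}. For $T\mapsto\mathbb{D}c(f)(T_+)$, both $f$ and $rc(f)$ provide such a lift. Hence $rc\simeq\id$.

Conversely, every partial map commutes with the diagonals $T_+\to T_+\wedge T_+$. This gives a multiplicative functor from $\Fin_{H,+}^\op$ to the non-unital commutative algebras in $\Fin_{H,+}^\op$, which is a section of the forgetful functor. No coherences are involved, as these are ordinary categories. Consequently each $F\in\Mult(\Fin_{H,+},\D^\dbl)$ lifts, naturally in $F$, to a multiplicative functor $\widetilde F\colon\Fin_{H,+}\to\E$ with $V\widetilde F\simeq F$.

On objects and on everywhere defined maps, $\widetilde F$ agrees with $(rF)_+$. Every partial map is a collapse map $T_+\to U_+$ followed by an everywhere defined map. The functor $\widetilde F$ sends the collapse map to a partial map from $rF(T)$ to $rF(U)$. Its domain is cut out by $F(\chi_U)$, so it is $rF(U)$. On this domain it is the identity, because the collapse map is a retraction. Thus $\widetilde F=(rF)_+$ as multiplicative functors of ordinary categories, naturally in $F$. Applying $V$ gives $cr\simeq\id$.
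\end{proof}

Recall that the category $\An^H_*$ of pointed $H$-anim\ae{} is the free sifted cocompletion of $\Fin_{H,+}$. The category $\Sp^H$ is obtained from it by inverting the regular representation sphere $S^\rho$, whose cyclic permutation on $(S^\rho)^{\wedge3}$ is homotopic to the identity \cite[\S9]{BH21}. By \cite[Lem.~4.1]{BH21}, this inversion has its universal property among functors which preserve only sifted colimits. We use this in the following form.

\begin{quote}
$(\ast)$ Restriction to $\Fin_{H,+}$ identifies the multiplicative functors $\Sp^H\to\D$ that preserve sifted colimits with those multiplicative functors $\Fin_{H,+}\to\D$ whose sifted extension sends $S^\rho$ to an invertible object.
\end{quote}

\begin{theorem}\label{thm:class}
If $\D$ has enough points, then $F\mapsto\big(T\mapsto\Spec F(\mathbb{D}\Sigma^\infty_+T)\big)$ is an equivalence
\[
\Mult(\Sp^{H,\omega},\D)\xrightarrow{\ \sim\ }\Lex(\Fin_H,\Et(\D)).
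\]
\end{theorem}
\begin{proof}
By Corollary~\ref{cor:poly}, the source is the anima of multiplicative functors $\Sp^H\to\D$ which preserve sifted colimits. Their restrictions to $\Fin_{H,+}$ take dualisable values. By $(\ast)$ and Proposition~\ref{prop:pointed}, it remains to show that the sifted extension of any $F\in\Mult(\Fin_{H,+},\D^\dbl)$ inverts $S^\rho$.

Let $\varphi$ be a point. By Lemma~\ref{lem:corep}, $r(\varphi F)=\Map_H(S,-)$ for a finite $H$-set $S=H/K_1\sqcup\dots\sqcup H/K_d$. Since $r$ is an equivalence,
\[
\varphi F(Y)\simeq\Sigma^\infty\big(Y^{K_1}\wedge\dots\wedge Y^{K_d}\big)
\]
for $Y\in\Fin_{H,+}$, and hence for all $Y\in\An^H_*$. In particular $\varphi F(S^\rho)$ is a sphere. Applying Lemma~\ref{lem:bounded} to the value of $rF$ on a trivial $H$-set with two elements gives a bound $d\leq d_0$ independent of $\varphi$.

Now $S^\rho$ is the realisation of $Y_\bullet=(\Delta^1/\partial\Delta^1)^{\wedge H}$, a simplicial object of $\Fin_{H,+}$ of dimension $|H|$. The skeletal filtration of $F(S^\rho)=|F(Y_\bullet)|$ has dualisable graded pieces. By the displayed formula, those in degrees above $d_0|H|$ are killed by every point, so they vanish. Thus $F(S^\rho)$ is dualisable. Its evaluation map becomes an equivalence under every point, so $F(S^\rho)$ is invertible.
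\end{proof}

\subsection{\'Etale algebras in $G$-spectra}
To make Theorem~\ref{thm:class} explicit we describe $\Et(\Sp^G)$ for a finite group $G$. A finite $G$-set $T$ gives the object $\Spec\mathbb{D}\Sigma^\infty_+T$, which we again denote by $T$.

Let $X=\Spec A\in\Et(\Sp^G)$ and write $X_K$ for the finite set $\Phi^KX$. The group $G$ acts on $\coprod_KX_K$ by conjugation, with $K$ acting trivially on $X_K$. The spectrum $A$ is connective, since it is compact and its geometric fixed points are connective. The ring $R=\pi_0^GA$ is a finitely generated abelian group. Geometric fixed points give a homomorphism of \emph{marks}
\[
\chi\colon R\longrightarrow R'=\Big\{G\text{-invariant functions }\textstyle\coprod_KX_K\to\Z\Big\}.
\]
It becomes an isomorphism after inverting $|G|$, by the splitting
\begin{equation}\label{eq:split}
\Sp^G[1/|G|]\simeq\prod_{(K)}\Fun\big(BW_GK,\Sp[1/|G|]\big).
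\end{equation}
If $\chi(a)=0$, then $A[a^{-1}]$ has trivial geometric fixed points, so $a$ is nilpotent. Hence every idempotent of $\chi(R)$ lifts to $R$ and defines a summand of $X$.

\begin{lemma}[cf.~\cite{NPR24}]\label{lem:pgroup}
If $G$ is a $p$-group, then $\Fin_G\to\Et(\Sp^G)$ is an equivalence.
\end{lemma}
\begin{proof}
The functor $X\mapsto X_e$ is a left inverse, so it suffices to show that it is fully faithful. It preserves finite limits. It is also conservative. Indeed, by \eqref{eq:smith} and induction, a map which is bijective on $X_e$ induces mod $p$ equivalences on all geometric fixed points, and these are then bijections of finite sets.

Let $U\subset X_e$ be $G$-stable. It defines an idempotent in $\pi_0(A^\wedge_p)^{hG}$. By Carlsson's theorem \cite{Car84}, this ring is $R\otimes\Z_p$. The marks of the idempotent are $0$ or $1$, so they form an idempotent $u\in R'$ which lies in $\chi(R)\otimes\Z_p$. As $R'/\chi(R)$ is a finite $p$-group, $u\in\chi(R)$. Thus $U$ comes from a summand of $X$.

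Given a $G$-map $X_e\to Y_e$, its graph therefore comes from a summand of $X\times Y$. That summand projects isomorphically to $X$ by conservativity, so the functor is full. It is faithful because it is conservative and preserves equalisers.
\end{proof}

Write $O^pK$ for the smallest normal subgroup of $K$ with $p$-group quotient. The group $K$ is \emph{$p$-perfect} if $O^pK=K$. A \emph{twisted $G$-set} $T$ consists of the following data.
\begin{itemize}
\item Finite sets $T_K$ for $K\leq G$, and an action of $G$ on $\coprod_KT_K$ such that $gT_K=T_{gKg^{-1}}$ and $K$ acts trivially on $T_K$.
\item For each prime $p$, a $G$-equivariant family of bijections $\theta_p\colon T_K\to(T_{O^pK})^K$, which are identities for $p$-perfect $K$.
\end{itemize}
Morphisms are the families of maps preserving this structure. Finite limits are computed separately for each $K$.

Every $X\in\Et(\Sp^G)$ gives a twisted $G$-set $(X_K)$. Namely, $Y=\Phi^{O^pK}X$ is a $K/O^pK$-set by Lemma~\ref{lem:pgroup}. Both maps in
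\[
X_K\longleftarrow\Map_{\Et(\Sp^{K/O^pK})}(\ast,Y)\longrightarrow(X_{O^pK})^K
\]
are thus bijections, and we let $\theta_p$ be the composite.

\begin{proposition}\label{prop:twisted}
This construction is an equivalence from $\Et(\Sp^G)$ to the category of twisted $G$-sets.
\end{proposition}
\begin{proof}
\emph{Full faithfulness.} The functor is conservative and preserves finite limits. By the graph argument above, it suffices to show that the characteristic function $u\in R'$ of a subobject of $(X_K)$ lies in $\chi(R)$. The map $\Spec R'\to\Spec\chi(R)$ is finite and surjective, so we need only show that $u$ is constant on its fibres. In characteristic zero the fibres are singletons. So let $t,t'\in\coprod_KX_K$ be such that $\chi(a)(t)$ and $\chi(a)(t')$ are divisible by $p$ for the same elements $a\in R$. We must show that $u(t)=u(t')$.

For $t\in X_K$ we have $\chi(a)(t)\equiv\chi(a)(\theta_pt)$ modulo $p$. Indeed, these are two marks of the element of the Burnside ring of $K/O^pK$ obtained by pulling back $\Phi^{O^pK}a$ along the map $\ast\to Y$ given by $t$. Also $u(t)=u(\theta_pt)$. We may thus assume that $t\in X_P$ and $t'\in X_{P'}$, where $P$ and $P'$ are $p$-perfect and $|P'|\geq|P|$.

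Let $M\leq N_GP$ be the preimage of a Sylow $p$-subgroup of $W_GP$. By Lemma~\ref{lem:pgroup}, the $N_GP$-orbit of $t$ defines an idempotent of $\pi_0^{M/P}\Phi^PA$. Since $A$ is connective, this lifts to $\pi_0^MA$. Let $a\in R$ be the transfer of a lift. Every $p$-perfect subgroup of $M$ lies in $P$. So $(G/M)^P=N_GP/M$, and $(G/M)^{P'}$ is empty unless $P'$ is conjugate to $P$. By the double coset formula, $\chi(a)(t)=[N_GP:M]$ is prime to $p$, while $\chi(a)(t')=0$ unless $t'$ lies in the $G$-orbit of $t$. Hence $t'$ does lie in this orbit, and $u(t)=u(t')$.

\emph{Essential surjectivity.} Let $T$ be a twisted $G$-set, and assume $G\neq e$. For a prime $p$ dividing $|G|$, let $\Lambda_p$ be obtained from $\Z$ by inverting the other primes dividing $|G|$. Let $P$ be $p$-perfect. By \cite{Dre69}, the Burnside ring of $N_GP$ with coefficients in $\Lambda_p$ has an idempotent $e_P$ whose mark at $K$ is $1$ precisely when $O^pK=P$. Put
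\[
A_p=\prod_{(P)}\mathrm{Coind}_{N_GP}^G\big((\mathbb{D}\Sigma^\infty_+T_P\otimes\bS_{\Lambda_p})[e_P^{-1}]\big),
\]
where the product is over conjugacy classes of $p$-perfect subgroups, and $\bS_{\Lambda_p}$ is the corresponding localisation of the sphere. This is a direct factor of the localised algebra of a finite $G$-set, so it is \'etale over $\bS_{\Lambda_p}$. The double coset formula shows that $\Phi^KA_p$ is the product of copies of $\bS_{\Lambda_p}$ indexed by $(T_{O^pK})^K$, which we identify with $T_K$ by $\theta_p$.

Under \eqref{eq:split}, every $A_p[1/|G|]$ is thereby identified with the algebra attached to the family of $W_GK$-sets $T_K$. The schemes $\Spec\Lambda_p$ form an open cover of $\Spec\Z$, and any two of them meet in $\Spec\Z[1/|G|]$. The $A_p$ therefore glue to a commutative algebra $A$ in $\Sp^G$. It is \'etale, because dualisability is local and the idempotent of the multiplication is unique. By construction $(\Spec A)_K=T_K$. The bijection $\theta_p$ of $\Spec A$ can be read off from $A_p$, where it is the given one.
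\end{proof}

\subsection{Twisted bisets}

\begin{definition}\label{def:biset}
A \emph{twisted $(G,H)$-biset} consists of the following data.
\begin{itemize}
\item Finite $H$-sets $S_K$ for $K\leq G$, and an action of $G$ on $\coprod_KS_K$ by $H$-maps such that $gS_K=S_{gKg^{-1}}$ and $K$ acts trivially on $S_K$.
\item For each prime $p$, a $(G\times H)$-equivariant family of bijections $S_{O^pK}/K\to S_K$, which are identities for $p$-perfect $K$.
\end{itemize}
\end{definition}

A finite $(G\times H)$-set $S$ gives the twisted biset $S_K=S/K$. If $G$ is a $p$-group, then $O^pK=e$ for all $K$, and this is an equivalence of groupoids.

\begin{theorem}\label{thm:bisets}
For finite groups $G$ and $H$, the anima $\Mult(\Sp^{H,\omega},\Sp^G)$ is the groupoid of twisted $(G,H)$-bisets. The functor $F$ attached to $(S_K)$ satisfies
\[
\Phi^KF(X)\simeq\Phi^{M_1}X\otimes\dots\otimes\Phi^{M_d}X,\qquad\text{where }S_K\cong H/M_1\sqcup\dots\sqcup H/M_d.
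\]
The functors attached to $(G\times H)$-sets are the finite tensor products of the functors $N_L^G\alpha^*\Phi^K$, for $K\leq H$, $L\leq G$ and homomorphisms $\alpha\colon L\to W_HK$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:class} and Proposition~\ref{prop:twisted}, we must describe the finite-limit-preserving functors from $\Fin_H$ to twisted $G$-sets. By Lemma~\ref{lem:corep}, their components have the form $\Map_H(S_K,-)$. Since $\Map_H(S_{O^pK},-)^K=\Map_H(S_{O^pK}/K,-)$, the Yoneda lemma turns the remaining structure into that of a twisted biset. The formula for $\Phi^KF$ follows from Theorem~\ref{thm:class} for $\D=\Sp$, as both sides restrict to $\Map_H(S_K,-)$.

Disjoint unions correspond to tensor products. A transitive $(G\times H)$-set has the form $S=G\times_L(H/K)$, where $L$ acts through some $\alpha\colon L\to W_HK$. In this case $\Map_H(S,T)=\Map_L(G,\alpha^*T^K)$, and this is the effect of $N_L^G\alpha^*\Phi^K$ on finite $H$-sets.
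\end{proof}

The equivalence of Theorem~\ref{thm:class} is given by restriction to \'etale algebras, so it is compatible with composition. With Lemma~\ref{lem:pgroup} we obtain the following.

\begin{corollary}
The categories $\Sp^{G,\omega}$, for $G$ of prime power order, span a full subcategory of the category of symmetric monoidal categories which is equivalent to the $(2,1)$-category of these groups and finite bisets.\qed
\end{corollary}

\begin{example}\label{ex:c6}
Let $G=C_6$. The primes $2$ and $3$ each identify $S_{C_6}$ with $S_e/C_6$. A twisted biset is thus a biset $S$ together with an $H$-automorphism $\sigma$ of $S/C_6$, and ordinary bisets are those with $\sigma=\id$. Take $H=e$, let $S$ consist of two fixed points, and let $\sigma$ exchange them. We obtain a multiplicative functor $\Sp^\omega\to\Sp^{C_6}$ which agrees with the inflation of $X\otimes X$ on every proper subgroup and on geometric fixed points. It is not equivalent to the functor attached to any biset.
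\end{example}

\section{Normed structures}\label{sec:norms}

Let $G$ be a compact Lie group. Let $\N\subset\Orb_G$ be an atomic orbital subcategory consisting of maps with finite fibres, and write $\N_{\mathrm{fin}}$ for the largest one. We use the language of \cite[\S\S2--3]{HJS26}. Thus an $\N$-normed $G$-category is a product-preserving functor from the category of spans of finite disjoint unions of orbits, with $\N$-admissible forward maps, to categories. An admissible map $x\colon X\to O$ gives a multiplicative functor $x_\otimes$, which we write as $N_K^L$ when $x$ is $G/K\to G/L$.

Let $\uSp_G$ be the $G$-category of genuine spectra, regarded as a diagram of symmetric monoidal categories under the smash product. Its value at $O=G/L$ is $\Sp^O=\Sp^L$, and we write $\Phi^O=\Phi^L$.

\begin{definition}
$\Norm_\N(G)$ is the anima of extensions of this diagram to an $\N$-normed $G$-category whose norm functors preserve filtered colimits.
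\end{definition}

Norms preserve dualisable objects, so it is equivalent to consider all extensions on compact objects. By \cite[Thm.~D and \S4.1]{HJS26}, the anima of distributive $\N$-normed structures on the $G$-category $\uSp_G$ with unit $\bS$ is contractible. This also holds for the trivial $\N$, where the structure is the smash product. Taking fibres, the distributive structures form a contractible component of $\Norm_\N(G)$. We call this the \emph{standard} structure. It satisfies $N_K^L\Sigma^\infty_+A\simeq\Sigma^\infty_+\Map_K(L,A)$, and hence
\begin{equation}\label{eq:diag}
\Phi^LN_K^L\Sigma^\infty_+A\simeq\Sigma^\infty_+A^K\qquad\text{for every finite $K$-complex }A.
\end{equation}

\begin{definition}
A point of $\Norm_\N(G)$ is \emph{diagonal at $L$} if \eqref{eq:diag} holds for all admissible $K\leq L$. Here only the existence of equivalences of spectra is required, with no naturality. It is \emph{diagonal} if it is diagonal at every $L$.
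\end{definition}

\subsection{Recognising geometric fixed points}

\begin{proposition}\label{prop:recognise}
Let $K$ be a compact Lie group and $\Psi\colon\Sp^{K,\omega}\to\Sp$ a multiplicative functor. Suppose that, for one prime $p$,
\[
b_p\big(\Psi\Sigma^\infty_+A\big)=b_p\big(\Sigma^\infty_+A^K\big)
\]
for all finite $K$-complexes $A$. Then $\Psi\simeq\Phi^K$. Moreover, the component of $\Phi^K$ in $\Mult(\Sp^{K,\omega},\Sp)$ is contractible.
\end{proposition}
\begin{proof}
Taking $A$ to be two fixed points shows that $\Psi$ has degree one. It is therefore exact by Proposition~\ref{prop:exact}.

Let $K'<K$ be a proper subgroup and put $B=\Psi(\mathbb{D}\Sigma^\infty_+K/K')$. This is a finite $\mathbb{E}_\infty$-ring spectrum with trivial mod $p$ homology, so it is rationally trivial. A rationally trivial $\mathbb{E}_\infty$-ring is acyclic for all Morava $K$-theories of finite height, at all primes \cite[Thm.~2.1]{MNN15}. As $B$ is finite, $B=0$.

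The colimit-preserving extension of $\Psi$ thus kills the proper orbits. Colimit-preserving multiplicative functors with this property are those which factor through the localisation $\Phi^K\colon\Sp^K\to\Sp$. They form the anima of points of $\Sp$, which is contractible.
\end{proof}

\begin{corollary}\label{cor:component}
Suppose a normed structure is diagonal at $L$. Let $x\colon X\to O=G/L$ be admissible, and let $X_1,\dots,X_n$ be the orbits of $X$. Then $\Phi^Ox_\otimes\simeq\bigotimes_i\Phi^{X_i}$, and the component of this functor in $\Mult(\Sp^{X,\omega},\Sp)$ is contractible.
\end{corollary}
\begin{proof}
We have $\Mult(\Sp^{X,\omega},\Sp)\simeq\prod_i\Mult(\Sp^{X_i,\omega},\Sp)$. Apply Proposition~\ref{prop:recognise} in each factor. The equivalence extends from compact objects because both sides preserve filtered colimits.
\end{proof}

\subsection{Diagonal structures are distributive}

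\begin{lemma}\label{lem:colim}
Let $O$ be an orbit and $\underline{I}$ a small category parametrised over $O$. A cocone $\underline{I}^\triangleright\to\uSp_G$ over $O$ is a parametrised colimit if and only if, for every map of orbits $O'\to O$, the composite
\[
(\underline{I}^{O'})^\triangleright\longrightarrow\Sp^{O'}\xrightarrow{\ \Phi^{O'}\ }\Sp
\]
is a colimit cocone.
\end{lemma}
\begin{proof}
Let $\underline{\mathcal{Z}}$ be the full parametrised subcategory, over $O$, of the spectra whose restrictions to all proper orbits vanish. Its value is $\Sp$ at $O$ and is terminal elsewhere. Parametrised functors $\underline{I}\to\underline{\mathcal{Z}}$ are thus ordinary functors $\underline{I}^O\to\Sp$, and parametrised colimits in $\underline{\mathcal{Z}}$ are the corresponding ordinary ones. The inclusion of $\underline{\mathcal{Z}}$ has a parametrised left adjoint, given by $\Phi^O$ at $O$, and left adjoints preserve parametrised colimits.

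Parametrised colimits are stable under restriction to $O'$, so the condition is necessary. For sufficiency, compare the given cocone with the colimit and use that geometric fixed points are jointly conservative.
\end{proof}

\begin{proposition}\label{prop:dist}
Every diagonal point of $\Norm_\N(G)$ is distributive.
\end{proposition}
\begin{proof}
Let $x\colon X\to O$ be admissible and let $\underline{I}^\triangleright\to\uSp_G$ be a parametrised colimit cocone over $X$. Distributivity \cite[\S\S3.1--3.2]{HJS26} asks that the composite
\[
(x_*\underline{I})^\triangleright\longrightarrow x_*(\underline{I}^\triangleright)\longrightarrow x_*X^*\uSp_G\xrightarrow{\ x_\otimes\ }O^*\uSp_G
\]
be a parametrised colimit. Evaluate it at $O'\to O$ and apply $\Phi^{O'}$. If $Z_1,\dots,Z_n$ are the orbits of $X\times_OO'$, Corollary~\ref{cor:component} identifies the result with
\[
\Big(\prod_i\underline{I}^{Z_i}\Big)^\triangleright\longrightarrow\prod_i(\underline{I}^{Z_i})^\triangleright\longrightarrow\prod_i\Sp^{Z_i}\xrightarrow{\ \bigotimes_i\Phi^{Z_i}\ }\Sp.
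\]
By Lemma~\ref{lem:colim}, this is a tensor product of colimit cocones, and so is a colimit cocone. The same lemma now gives the claim.
\end{proof}

\subsection{Solvable and non-solvable groups}

\begin{proposition}\label{prop:solvable}
Every point of $\Norm_\N(G)$ is diagonal at each subgroup $L$ for which $\pi_0L$ is solvable.
\end{proposition}
\begin{proof}
We induct on the order of $\pi_0L$. If $L$ is connected, it has no proper subgroup of finite index and there is nothing to prove. Otherwise, choose a normal subgroup $L'\leq L$ whose quotient $C$ is cyclic of prime order $p$. By induction, our structure is diagonal at $L'$.

Let $x\colon X=G/K\to O=G/L$ be admissible. Put $O'=G/L'$, and let $x'\colon X'\to O'$ be the base change of $x$. The group $C$ acts on $O'$ over $O$, and hence on the whole pullback square. As the normed structure is a functor on spans, we obtain a $C$-equivariant equivalence of multiplicative functors
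\[
\mathrm{res}^O_{O'}\circ x_\otimes\simeq x'_\otimes\circ\mathrm{res}^X_{X'}.
\]
For $Y\in\Sp^L$, the underlying spectrum with $C$-action of the genuine $C$-spectrum $\Phi^{L'}Y$ is $\Phi^{O'}\mathrm{res}^O_{O'}Y$. The underlying spectrum with $C$-action of $\Phi^{L'}N_K^L(-)$ is therefore the composite of $\mathrm{res}^X_{X'}$ with the homotopy fixed point
\[
\Phi^{O'}x'_\otimes\in\Mult(\Sp^{X',\omega},\Sp)^{hC}.
\]

The $C$-action on $\Sp^{X'}$ and the equivariant functor $\mathrm{res}^X_{X'}$ belong to the underlying diagram $\uSp_G$, so they are the same for our structure and for the standard one. By Corollary~\ref{cor:component}, the two functors $\Phi^{O'}x'_\otimes$ lie in the same component, and that component is contractible. They therefore agree as homotopy fixed points.

Thus, for a finite $K$-complex $A$, the compact $C$-spectrum $\Phi^{L'}N_K^L\Sigma^\infty_+A$ has the same underlying spectrum with $C$-action as for the standard structure. Its geometric fixed points are $\Phi^LN_K^L\Sigma^\infty_+A$. By \eqref{eq:smith}, and by \eqref{eq:diag} for the standard structure,
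\[
b_p\big(\Phi^LN_K^L\Sigma^\infty_+A\big)=b_p\big(\Sigma^\infty_+A^K\big).
\]
Proposition~\ref{prop:recognise} now gives $\Phi^LN_K^L\simeq\Phi^K$.
\end{proof}

\begin{proposition}\label{prop:exotic}
If $G$ is not solvable, then $\Norm_{\N_{\mathrm{fin}}}(G)$ has a point which is not diagonal.
\end{proposition}
\begin{proof}
The Burnside ring $\pi_0^G\bS$ contains an idempotent $\varepsilon$ whose mark at a subgroup is $1$ if that subgroup is solvable and $0$ otherwise. See \cite{Dre69} for finite groups and \cite[\S5.11]{tD79}, \cite{FO05} in general. It splits the diagram of symmetric monoidal categories as
\[
\uSp_G\simeq\underline{\mathcal{S}}\times\underline{\mathcal{S}}',\qquad\underline{\mathcal{S}}=\uSp_G[\varepsilon^{-1}],\quad\underline{\mathcal{S}}'=\uSp_G[(1-\varepsilon)^{-1}].
\]

The projection $\pi$ to $\underline{\mathcal{S}}$ is a Bousfield localisation. It inverts precisely the maps which are equivalences on the geometric fixed points of all solvable subgroups. By Corollary~\ref{cor:component}, these maps are closed under the standard norms. Hence $\underline{\mathcal{S}}$ has a normed structure for which $\pi$ is a normed functor \cite[\S2.4]{HJS26}.

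Form the fibre of $\pi$ over the unit in normed $G$-categories. Its underlying diagram of symmetric monoidal categories is $\underline{\mathcal{S}}'$. Its norms send $Y$ to the $\underline{\mathcal{S}}'$-component of the standard norm of $(\unit,Y)$, so they preserve filtered colimits. The product of this fibre with $\underline{\mathcal{S}}$ is a point of $\Norm_{\N_{\mathrm{fin}}}(G)$.

There is a finite-index inclusion $K\leq L$ of subgroups with $K$ solvable and $L$ not. If the identity component of $G$ is a torus, take it for $K$ and take $L=G$. Otherwise $G$ contains $SU(2)$ or $SO(3)$. We may then take $K=e$ and let $L$ be the binary icosahedral or the icosahedral group.

The category $\underline{\mathcal{S}}'$ is terminal at $G/K$, and $\Phi^L$ factors through $\underline{\mathcal{S}}'$. So in the new structure $\Phi^LN_K^L$ is constant with value $\bS$. This contradicts \eqref{eq:diag} for $A=\varnothing$.
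\end{proof}

\begin{theorem}\label{thm:norms}
Let $G$ be a compact Lie group.
\begin{enumerate}[label=(\arabic*)]
\item A point of $\Norm_\N(G)$ is distributive if and only if it is diagonal. These points form a contractible component.
\item If $G$ is solvable, then $\Norm_\N(G)$ is contractible for every $\N$.
\item If $G$ is not solvable, then $\Norm_{\N_{\mathrm{fin}}}(G)$ is disconnected.
\end{enumerate}
\end{theorem}
\begin{proof}
Distributive structures are standard, and hence diagonal by \eqref{eq:diag}. The converse is Proposition~\ref{prop:dist}, which proves (1). Parts (2) and (3) follow from (1) together with Propositions~\ref{prop:solvable} and~\ref{prop:exotic}, respectively.
\end{proof}

Theorems~\ref{thm:bisets} and~\ref{thm:norms} together prove the Main Theorem.

\end{document}
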